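\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Increased lifespan and sharp stability time for 3d compressible ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isentropic compressible ideal MHD equations in $\R^3$ near a uniform magnetic field whose Alfv\'en speed exceeds the sound speed. Perturbations of size $\eps$ in a high Sobolev norm, with no localization or symmetry, are shown to remain of size $\eps$ up to times of order $\eps^{-12/7}$. For the usual pressure laws this time scale is optimal.
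\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Long time existence near a uniform magnetic field}

A uniform magnetic field stabilizes an incompressible ideal plasma: small localized perturbations split into two Alfv\'en packets and exist for all time \cite{BSS,CL,HXY,WZ}. The compressible model is
\begin{equation}\label{MHD}
\begin{aligned}
\partial_t\rho+\dv(\rho u)&=0,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla\big(p(\rho)+\tfrac12|B|^2\big)&=B\cdot\nabla B,\\
\partial_tB-\curl(u\times B)=0,\qquad \dv B&=0,
\end{aligned}
\end{equation}
for a density $\rho$, a velocity $u$ and a magnetic field $B$ on $\R^3$, with a smooth pressure law $p$. Here small data can blow up \cite{Ram,JZ}, so the question is how long a uniform state persists. We choose units in which this state is $(\rho,u,B)=(1,0,e_3)$. The Alfv\'en speed is then $1$ and the sound speed is $c:=\sqrt{p'(1)}$.

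Local theory \cite{Maj} controls a perturbation of size $\eps$ for a time $\eps^{-1}$, and we know of no better lower bound for general small data. The obstacle is that Alfv\'en waves do not decay, while they are coupled to magnetosonic waves which steepen. We determine the correct time scale in the magnetically dominated regime $c<1$.

\begin{theorem}\label{thm:main}
Let $0<c<1$ and let $N\ge320$ be even. There are $\eps_0,M,K_0>0$ with the following property. If $\dv B_0=0$ and $\norm{(\rho_0-1,u_0,B_0-e_3)}_{H^N}\le\eps\le\eps_0$, then the solution of \eqref{MHD} exists on $[0,T]$ with
\begin{equation}
T=M\eps^{-12/7},\qquad\text{and}\qquad \sup_{0\le t\le T}\norm{(\rho-1,u,B-e_3)(t)}_{H^N}\le K_0\eps .
\end{equation}
\end{theorem}

The exponent cannot be improved, whatever constant replaces $K_0$.

\begin{theorem}\label{thm:sharp}
Let $0<c<1$, $p''(1)+2p'(1)\ge0$, $N\ge3$ and $K>1$. There is $C_K$ such that for every small $\eps>0$ one can find $H^\infty$ perturbations with $\dv B_0=0$ and $\norm{(\rho_0-1,u_0,B_0-e_3)}_{H^N}\le\eps$ whose solution satisfies
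\[
\norm{(\rho-1,u,B-e_3)(t)}_{H^N}>K\eps\qquad\text{at some time } t\le C_K\eps^{-12/7}.
\]
\end{theorem}

Some comments are in order.

\begin{remark}
\begin{enumerate}
\item By scaling, Theorem \ref{thm:main} is also a large data result at small Mach and Alfv\'en numbers. Take the pressure $a^2p$ and the background field $ae_3$. Data with $\norm{(a(\rho_0-1),u_0,B_0-ae_3)}_{H^N}\le D$ then exist up to time $Ma^{5/7}D^{-12/7}$, once $a\ge D/\eps_0$.
\item The hypothesis on $p$ in Theorem \ref{thm:sharp} holds for all polytropic and isothermal gases.
\item The exponent comes from a ring of cusps on the slow wave front, where the linear decay rate is $t^{-5/6}$. A wave packet of dimensions $1\times T^{1/2}\times T^{1/3}$ and amplitude $T^{-1}$ travelling towards this ring stays coherent for a time $T$, during which it steepens. Its norm is $T^{-7/12}$.
\item Theorem \ref{thm:sharp} concerns the loss of uniform Sobolev control. We do not prove that a singularity forms on this time scale.
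\item We use $c<1$ to know that no wave overtakes an Alfv\'en wave along the field. The case $c\ge1$ is not treated. The value of $N$ has not been optimized.
\end{enumerate}
\end{remark}

\subsection{Main strategy}

We start from the method of Ko, Pausader, Takada and Widmayer \cite{KPTW} for rotating compressible fluids. They write two dispersion relations as the half sum and half difference of two distances, and resolve the decay according to where the curvature degenerates. They then run a single bootstrap for a high energy and an $L^1_tL^\infty_x$ norm, the latter being recovered from inhomogeneous Strichartz estimates. The magnetosonic dispersion relations have the same two-center form, see \eqref{disp}, and this scheme produces the small parameter $\eps T^{7/12}$.

Two parts of the solution are too large in $L^1_tL^\infty_x$. One consists of the Alfv\'en waves. The other consists of the slow waves with frequency almost orthogonal to the field, which move almost rigidly along the field at the speeds $\pm c_T$, where $c_T:=c/\sqrt{1+c^2}$. We measure both in maximal function norms adapted to moving horizontal slabs, and pair these with bounds on the energy that crosses the slabs. Null structures handle the waves that do not cross. At top order we use three energies: one for the field-aligned vorticities, one for the slow amplitudes, and one for time derivatives. The last is corrected so that horizontal gradients of the rigid slow waves drop out. This is needed because fast waves can remain in a slab of speed $c_T$ indefinitely.

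\subsubsection{Comparison to previous works}

A bootstrap similar to that of \cite{KPTW} appears in \cite{JK}. For incompressible ideal MHD with rotation, where the Alfv\'en waves become dispersive, Knobel and Yao \cite{KY} obtain an almost quadratic lifespan for localized data. All linear waves disperse in these three works. For compressible ideal MHD, shock formation in plane symmetry is proved in \cite{ACY}, singular limits on bounded time intervals are studied in \cite{CJS}, and a global result with velocity damping is given in \cite{QWXZ}.

Several of our tools are classical. The geometry of magnetosonic wave fronts and the slower decay at cusps go back to Lighthill \cite{Lig}. Pairing local smoothing \cite{Kato} with maximal functions is due to Kenig, Ponce and Vega \cite{KPV}. Our weights are ghost weights in the sense of Alinhac \cite{Ali}, and letting them move slightly slower than the wave is a device from the KdV theory \cite{MM}. We use a normal form \cite{Sha} which reflects the fact that Alfv\'en waves keep $|B|$ constant \cite{BH}. One corrector is modelled on the Lagrangian displacement of \cite{FR}. The proof of Theorem \ref{thm:sharp} combines a Knapp example with a relative energy argument \cite{Daf}.

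\subsection{Structure of the paper}
Section \ref{sec:lin} describes the algebraic structure and states the linear estimates. Section \ref{sec:slab} contains two lemmas on moving slabs, and Section \ref{sec:decay} proves the linear estimates. The energy estimates are in Section \ref{sec:energy}, and Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Appendix \ref{sec:sharp} proves Theorem \ref{thm:sharp}.

\subsection{Notation}
We write $x=(x_h,x_3)$, $\curl_hu=\partial_1u_2-\partial_2u_1$, $\partial_0=\partial_t$, $\theta=\xi_3/|\xi|$ and $R_3=\partial_3\ip{D}^{-1}$. Repeated indices $j$ and $\nu$ are summed over $1,2,3$ and $0,\dots,3$ respectively. $S^m$ is the class of symbols with $|\partial^\alpha a(\xi)|\lesssim_\alpha\ip{\xi}^{m-|\alpha|}$. A term $O_X(a)$ has $X$ norm $\lesssim a$, uniformly in time. Implicit constants may depend on $p$ and $N$.

\section{Linear analysis}\label{sec:lin}

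\subsection{Symmetric form and null structure}
Our unknown is $W=(q,u,b)\in\R^7$, where $b=B-e_3$ and $q=p(\rho)+\frac12|B|^2-p(1)-\frac12$. For small $W$, $\rho=1+c^{-2}(q-b_3)+O(|W|^2)$ is a smooth function of $W$. With $D_t=\partial_t+u\cdot\nabla$, the system \eqref{MHD} becomes
\begin{equation}\label{eqW}
D_tq=B\cdot(B\cdot\nabla u)-(\rho p'+|B|^2)\dv u,\quad \rho D_tu=B\cdot\nabla B-\nabla q,\quad D_tB=B\cdot\nabla u-B\dv u,
\end{equation}
with the propagated constraint $\dv b=0$. Its standard symmetric form is $\A^\nu(W)\partial_\nu W=0$, where
\begin{gather*}
\A^0V\cdot V=\frac{(V_q-B\cdot V_b)^2}{\rho p'}+\rho|V_u|^2+|V_b|^2,\qquad \A^j=u_j\A^0+B_jJ+C^j,\\
JV=-(0,V_b,V_u),\qquad C^jV=(V_u\cdot e_j,\,V_qe_j,\,0).
\end{gather*}
Put $A^j=(\A^0)^{-1}\A^j$. Subscripts $0$ and $1$ on a function of $W$ denote its constant and linear Taylor terms. Then $(\partial_t+L)W=\NN(W,W)+\text{cubic terms}$, where $\NN(W,W')=-A_1^j(W)\partial_jW'$ and
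\begin{equation}\label{L}
LW=A_0^j\partial_jW=\big((1+c^2)\dv u-\partial_3u_3,\ \nabla q-\partial_3b,\ e_3\dv u-\partial_3u\big).
\end{equation}
The operator $L$ is skew-adjoint for the scalar product defined by $\A_0^0$. Define
\[
G_\pm W=(q,\,u_3,\,b_3,\,u_h\pm b_h),\qquad Z^\pm=\ker G_\pm,\qquad \Pi W=(0,u_3e_3,b_3e_3),\qquad Z^\parallel=\operatorname{ran}\Pi .
\]

\begin{lemma}\label{lem:null}
\begin{enumerate}
\item[(a)] $\A_1^\nu(V)V'\cdot V''=0$ for all $\nu$ if $V,V',V''$ all lie in $Z^+$, or all lie in $Z^-$.
\item[(b)] For $j=1,2$ and $V,V'\in Z^\parallel$ with $V$ small, $\A^j(V)=C^j$ and $A^j(V)V'=0$.
\item[(c)] If $\dv b=0$, the components of $(L\mp\partial_3)W$ are linear combinations of those of $\nabla G_\pm W$.
\item[(d)] $(\A_0^0\mp\A_0^3)V\cdot V\gtrsim|G_\pm V|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $Z^\pm$ both $\rho_1$ and $V_q-e_3\cdot V_b$ vanish, which gives (a) for $\nu=0$. Also $\A_1^j(V)V'=(V_u\pm V_b)_jV'=0$ there. Part (b) is read off from the definitions. Part (c) follows from \eqref{L} and $\dv u=\dv(u\pm b)$. For $V=(q,u,b)$ the form in (d) equals
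\[
|u_h\pm b_h|^2+b_3^2+c^{-2}(q-b_3)^2+u_3^2\mp2(q-b_3)u_3,
\]
and $c<1$.
\end{proof}

\subsection{Dispersion relations}
Set
\begin{equation}\label{disp}
\omega_f=\frac{d_++d_-}2,\qquad \omega_s=\frac{d_+-d_-}2,\qquad d_\pm(\xi)=\big|c\xi\pm|\xi|e_3\big|.
\end{equation}
These functions are smooth for $\xi\ne0$, $\omega_f\ge|\xi|$, and $\pm\omega_f,\pm\omega_s$ are the roots of
\begin{equation}\label{char}
\omega^4-(1+c^2)|\xi|^2\omega^2+c^2|\xi|^2\xi_3^2=0,\qquad\text{that is,}\qquad(\omega^2-\xi_3^2)(\omega^2-c^2|\xi|^2)=\omega^2|\xi_h|^2 .
\end{equation}

We need the slow mode at nearby states as well. For small $W$ let $\kappa=B\cdot\xi/|\xi|$ and $B_\perp=B-\kappa\xi/|\xi|$. Let $g=g(W,\xi)$ be the smaller root of $\kappa^2g^2-(|B|^2+\rho p')g+\rho p'=0$ (the only root if $\kappa=0$). It is smooth for $\xi\neq0$, and $g\in[c_T^2,c^2]$ at $W=0$. Thus $g<1$, and its equation can be written
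\begin{equation}\label{g}
\kappa^2g+\frac{g}{1-g}|B_\perp|^2=\rho p'.
\end{equation}
Substitution in \eqref{eqW} shows that $\xi_jA^j(W)r^\pm=\Lambda^\pm r^\pm$ for
\begin{equation}\label{slow}
\Lambda^\pm=u\cdot\xi\pm\sqrt{g/\rho}\;B\cdot\xi,\qquad r^\pm=\Big(g\kappa^2,\ \pm\sqrt{g/\rho}\,\big(B+\tfrac{g}{1-g}B_\perp\big),\ -\tfrac g{1-g}B_\perp\Big).
\end{equation}
At $W=0$ we have $\Lambda^\pm=\pm\omega_s=\pm\sqrt g\,\xi_3$, and $r^\pm\in Z^\parallel$ when $\theta=0$. For $0<|\theta|<1$ the larger root gives in the same way eigenvectors for $\pm\omega_f$. Hence a field with $\dv b=0$ splits orthogonally into fast, slow and Alfv\'en parts $W_F^\pm$, $W_S^\pm$, $W_A^\pm$, on which $L$ acts as $\pm i\omega_f(D)$, $\pm i\omega_s(D)$, $\pm\partial_3$. Here
\begin{equation}\label{alf}
W_A^\pm=(0,a^\pm,\mp a^\pm)\in Z^\pm,\qquad a^\pm=\tfrac12\big(\nabla_h^\perp\Delta_h^{-1}\curl_h(u\mp b),0\big).
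\end{equation}
The seventh eigenvalue of $\xi_jA_0^j$ is $0$, and the constraint removes it.

\begin{lemma}\label{lem:speed}
There is $c_0>0$ such that $c_T+c_0\theta^2\le\partial_{\xi_3}\omega_s\le1-c_0$.
\end{lemma}

\begin{proof}
At $W=0$ we have $\theta^2=((1+c^2)g-c^2)/g^2$, so $dg/d(\theta^2)=g^3/(2c^2-(1+c^2)g)>0$ and
\[
\partial_{\xi_3}\omega_s=\sqrt g\,\Big(1+\theta^2\frac{(1-g)(c^2-g)}{(c^2-g)+c^2(1-g)}\Big).
\]
This is at least $\sqrt g\ge c_T+c_0\theta^2$. Since $c^2(1-g)\ge c^2-g$, it is at most $\sqrt g(3-g)/2\le c(3-c^2)/2<1$.
\end{proof}

The next lemma locates the degeneracy.

\begin{lemma}\label{lem:curv}
The surface $\{\omega_f=1\}$ has nonzero Gauss curvature. So does $\{\omega_s=1\}$, except on one circle. Near that circle it is given by $|\xi_h|=R(\xi_3)$, with $R''=0\neq R'''$ on the circle.
\end{lemma}

\begin{proof}
By \eqref{char}, both surfaces are given by $|\xi_h|^2=P(\xi_3)$, where
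\[
P(s)=\frac1{1+c^2-c^2s^2}-s^2=\frac{(1-s^2)(1-c^2s^2)}{1+c^2-c^2s^2}.
\]
The range is $|s|\le1$ for $\omega_f$ and $1/c\le s<1/c_T$ for $\omega_s$. The zeros of $P$ are simple, so the curvature is nonzero on the axis. Elsewhere it vanishes exactly where $R''$ does, with $R=\sqrt P$. Now $4R^3R''=Q:=2PP''-(P')^2$ and $Q'=2PP'''$. The geometric series shows that $P'''>0$ on $(0,1/c_T)$. Therefore $Q\le Q(1)<0$ on $[0,1]$. On $(1/c,1/c_T)$ we have $Q'>0$, with $Q(1/c)<0$ and $Q\to+\infty$ at the pole. So $Q$ has exactly one zero there, and it is simple.
\end{proof}

\subsection{Decay and space-time estimates}
Let $\varphi\in C_c^\infty(\R^3\setminus0)$ be radial. For a smooth cutoff $\psi$ put
\[
I[\omega,\psi](t,x)=\int e^{i(x\cdot\xi-t\omega(\xi))}\varphi(\xi)\psi(\theta)\,d\xi .
\]

\begin{proposition}\label{prop:decay}
We have $|I[\omega_f,1]|\lesssim\ip t^{-1}$, and $|I[\omega_s,\psi]|\lesssim_\psi\ip t^{-5/6}$ if $\psi$ vanishes near $0$. Moreover there is a small dyadic $\delta_1>0$ such that for $\delta\le\delta_1$ and $\psi\in C_c^\infty(-2,2)$, the function $I_\delta=I[\omega_s,\psi(\cdot/\delta)]$ satisfies $|I_\delta|\lesssim\delta$ and
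\begin{align}
|I_\delta|&\lesssim\delta\ip{\delta^3t}^{-1}&&\text{if }\psi=0\text{ on }[-\tfrac14,\tfrac14],\label{dec1}\\
|I_\delta|&\lesssim\delta\ip{\delta(x_3-c_Tt)}^{-2}&&\text{if }|x_3-c_Tt|\ge C\delta^2|t|.\label{dec2}
\end{align}
\end{proposition}

Fix a large $T$. All space-time norms are taken over $[0,T']\times\R^3$ for some $T'\le T$. For a speed $v$ and a width $\ell\ge1$, consider the slabs $\Gamma_i=\{i\ell\le x_3-vt<(i+1)\ell\}$, $i\in\mathbb Z$, and the norms
\[
\norm f_{\K(v,\ell)}=\sup_i\ell^{-1/2}\norm f_{L^2(\Gamma_i)},\qquad \norm f_{\M(v,\ell)}=\Big(\ell\sum_i\norm f_{L^\infty(\Gamma_i)}^2\Big)^{1/2}.
\]
Clearly
\begin{equation}\label{KM}
\norm{ff'}_{L^1L^2}\le T^{1/2}\norm f_{\M(v,\ell)}\norm{f'}_{\K(v,\ell)},\qquad \norm f_{\K(v,\ell)}\lesssim\norm f_{\K(v,1)}\le T^{1/2}\norm f_{L^\infty L^2}.
\end{equation}

Let $\delta_0\in[T^{-2/7},2T^{-2/7})$ be dyadic. From now on $\delta$ ranges over the dyadic numbers in $[\delta_0,\delta_1]$, and
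\[
v_\delta:=c_T(1-\delta^2).
\]
Let $W^\pm_{S,\delta}$ be the part of $W_S^\pm$ with frequencies $\delta/2<|\theta|\le\delta$, or $|\theta|\le\delta_0$ when $\delta=\delta_0$. We write
\begin{equation}\label{split}
W=\mathsf f+\mathsf o+z^++z^-+\sigma^++\sigma^-,\qquad z^\pm=W_A^\pm,\quad\sigma^\pm=\sum_\delta\sigma^\pm_\delta,\quad\sigma_\delta^\pm=\Pi W^\pm_{S,\delta}.
\end{equation}
The oblique part $\mathsf o$ is the part of $W_S^++W_S^-$ with $|\theta|>\delta_1$. The remainder $\mathsf f$ is the sum of the fast parts and of the $(1-\Pi)W_{S,\delta}^\pm$. Finally, let
\[
\norm W_{X^m}=\norm{W(0)}_{H^m}+\norm{(\partial_t+L)W}_{L^1H^m}.
\]

\begin{proposition}\label{prop:lin}
For any $W$ with $\dv b=0$,
\begin{align}
\norm{\mathsf o}_{L^2L^\infty}&\lesssim T^{1/12}\norm W_{X^3},\label{S1}\\
\norm{\mathsf f}_{L^2L^\infty}+\norm{\partial_3\sigma^\pm}_{L^2L^\infty}+\delta_0\norm{\sigma^\pm}_{L^2L^\infty}&\lesssim T^{1/14}\norm W_{X^3},\label{S2}\\
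\norm{z^\pm}_{\M(\pm1,1)}+\sum_\delta\norm{\sigma_\delta^\pm}_{\M(\pm v_\delta,1/\delta)}&\lesssim T^{1/14}\norm W_{X^3},\label{S3}\\
\norm{(G_\pm W,z^\mp,\mathsf o,\sigma^+,\sigma^-)}_{\K(\pm1,1)}+\sup_\delta\norm{\mathsf o}_{\K(\pm v_\delta,1)}&\lesssim\norm W_{X^0}.\label{S4}
\end{align}
\end{proposition}

Both propositions are proved in Section \ref{sec:decay}.

\section{Two lemmas on moving slabs}\label{sec:slab}

Put $k=N/2+10$. We call a symbol $m(\eta,\xi)$ \emph{admissible} if $|\partial^\alpha m|\lesssim_\alpha\ip\eta^{k-4}$ for all $\alpha$, and set
\[
\B_m(f,U)=\iint e^{ix\cdot(\eta+\xi)}m(\eta,\xi)\hat f(\eta)\hat U(\xi)\,d\eta\,d\xi .
\]
We write $\B$ for any such operator, and $\norm f_{\M^k}=\sum_{|\alpha|\le k}\norm{\partial^\alpha f}_\M$.

\begin{lemma}\label{lem:tri}
The following hold uniformly in $v$ and $\ell\ge1$. Multipliers in $S^0$ and bounded multipliers $m(D_h)$ are bounded on $\K(v,\ell)$. For admissible symbols, $\norm{\B(f,U)}_{L^2}\lesssim\norm f_{C^k}\norm U_{L^2}$ and
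\[
\int|\ip{\B(f,U),U'}|\,dt\lesssim T^{1/2}\norm f_{\M^k(v,\ell)}\min\big\{\norm U_{\K(v,\ell)}\norm{U'}_{L^\infty L^2},\ \norm U_{L^\infty L^2}\norm{U'}_{\K(v,\ell)}\big\}.
\]
\end{lemma}

\begin{proof}
Let $y_i=(x_3-vt)/\ell-i$ and $P_i=1+y_i^2$. Then $\norm U_\K\sim\sup_i\norm{P_i^{-1}U}_{L^2L^2}$. For the multipliers in question $P_i^{-1}m(D)P_i$ is bounded on $L^2$, which gives the first claim.

Next, decompose $\eta$ and $\xi$ smoothly into unit cubes centered at $n,n'\in\mathbb Z^3$. On each pair of cubes, $\B$ has a kernel of $L^1$ norm $\lesssim\ip n^{k-4}$. The piece of $f$ at frequency $n$ is bounded by $\ip n^{-k}\norm f_{C^k}$. For fixed $n$ the outputs are almost orthogonal in $n'$. Summing $\ip n^{-4}$ gives the $L^2$ bound.

Finally, split $f=\sum f_i$ with a smooth partition of unity, $f_i$ being supported where $|y_i|\le2$. A factor $y_i$ on the output or on $U$ can be moved onto $f_i$, at the cost of a term in which $m$ is replaced by $\ell^{-1}$ times a derivative of $m$. Hence
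\[
|\ip{\B(f_i,U),U'}|\lesssim\norm{f_i}_{C^k}\norm{P_i^{-1}U}_{L^2}\norm{P_i^{-1}U'}_{L^2}.
\]
Apply Cauchy--Schwarz in $t$ and in $i$. Use $\norm{P_i^{-1}U}_{L^2L^2}\lesssim\ell^{1/2}\norm U_\K$ and $\sum_i\norm{P_i^{-1}U'}^2_{L^2L^2}\lesssim T\norm{U'}_{L^\infty L^2}^2$, or the same bounds with $U,U'$ exchanged. (In the first line of the proof the equivalence is understood with this normalizing factor $\ell^{1/2}$.)
\end{proof}

Our weights are
\begin{equation}\label{weight}
h=\arctan\frac{x_3-vt-a}\ell,\qquad w=\sqrt{\partial_3h},\qquad a\in\R,
\end{equation}
so that $\sup_a\norm{wU}_{L^2L^2}\sim\norm U_{\K(v,\ell)}$ uniformly in $\ell$.

\begin{lemma}\label{lem:comm}
If $m\in S^1$, then $i[m(D),h]=w\big((\partial_{\xi_3}m)(D)+\ell^{-2}\mathcal R\big)w$ with $\norm{\mathcal R}_{L^2\to L^2}\lesssim1$. If $m\in S^0$, then $\norm{[m(D),w]U}_{L^2}\lesssim\ell^{-1}\norm{wU}_{L^2}$.
\end{lemma}

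\begin{proof}
The kernel of $i[m(D),h]$ is that of $(\partial_{\xi_3}m)(D)$ multiplied by $\frac{h(x)-h(y)}{x_3-y_3}$. We claim that
\[
\Big|\frac{h(x)-h(y)}{(x_3-y_3)w(x)w(y)}-1\Big|\lesssim\frac{(x_3-y_3)^2}{\ell^2}.
\]
By scaling take $\ell=1$. The quotient equals $\beta/\sin\beta$ with $\beta=h(x)-h(y)$, which settles the case $|x_3-y_3|\le1$. Otherwise use the mean value theorem and Peetre's inequality. The kernel of $\partial_{\xi_3}^3m\in S^{-2}$ is integrable, so the first assertion follows. For the second, use $|w(x)-w(y)|\le\ell^{-1}|x_3-y_3|w(y)$ and the integrability of the kernel of $\partial_{\xi_3}m\in S^{-1}$.
\end{proof}

\section{Dispersive decay estimates}\label{sec:decay}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
For the first two bounds we may assume by symmetry that $\omega>0$ on the support. Write $\xi=\tau\eta$ with $\omega(\eta)=1$ and $\tau\sim1$. If $|x|\ll|t|$, integrate by parts in $\tau$. If $|x|\gtrsim|t|$, the integral in $\eta$ is $O(|x|^{-1})$ wherever the curvature is nonzero \cite[Ch.~VIII]{Ste}. Near the circle of Lemma \ref{lem:curv} it takes the form
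\[
\int e^{i\tau x_3s}J_0\big(\tau|x_h|R(s)\big)\,a(\tau,s)\,ds,\qquad a\in C_c^\infty .
\]
If $|x_3|\gg|x_h|$, integrate by parts in $s$. Otherwise insert $J_0(y)=\sum_\pm e^{\pm iy}H_\pm(y)$, where $|H_\pm^{(n)}(y)|\lesssim y^{-1/2-n}$ for $y\gtrsim1$. Van der Corput's lemma with $R'''\ne0$ then gives $|x|^{-1/2-1/3}$.

For $I_\delta$, substitute $\xi_3=\delta\zeta$, which gives the factor $\delta$. The phase becomes
\[
x_h\cdot\xi_h+\delta(x_3-c_Tt)\zeta-\delta^3t\,\Psi_\delta,\qquad\Psi_\delta=\gamma_0\zeta^3|\xi_h|^{-2}+O_{C^\infty}(\delta^2),
\]
where $\gamma_0>0$ because $dg/d(\theta^2)>0$. The Hessian of $|\xi_h|^{-2}$ has eigenvalues $6|\xi_h|^{-4}$ and $-2|\xi_h|^{-4}$. When $|\zeta|\sim1$ and $\delta_1$ is small, stationary phase in $\xi_h$ gives \eqref{dec1}. Two integrations by parts in $\zeta$ give \eqref{dec2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
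By Duhamel's formula and Minkowski's inequality it suffices to treat free waves. Each mode is then a scalar flow applied to vector-valued data, and the mode projections are bounded on $L^2$. In \eqref{S1}--\eqref{S3} we consider $L^2$-normalized data at dyadic frequency $\lambda$, for which the kernels are $\lambda^3I(\lambda t,\lambda x)$. The resulting bounds are summable against the $H^3$ norm.

\emph{Strichartz estimates.} By $TT^*$ and Young's inequality, the square of the $L^2L^\infty$ norm is bounded by $\int_{-T}^T\lambda^3\norm{I(\lambda t)}_{L^\infty}dt$. For the fast waves, for $\mathsf o$, for $W_{S,\delta}^\pm$ with $\delta>\delta_0$, and for $W_{S,\delta_0}^\pm$, this is at most a constant times
\[
\lambda^2\log(2+\lambda T),\qquad\lambda^{13/6}T^{1/6},\qquad\delta^{-2}\lambda^2\log(2+\lambda T),\qquad\lambda^3\delta_0T,
\]
respectively. On $W^\pm_{S,\delta}$ the operator $1-\Pi$ gains a factor $\delta$ by \eqref{slow}, and $\partial_3$ gives a factor $\delta\lambda$. There are $O(\log T)$ values of $\delta$, and $\delta_0^3T\sim T^{1/7}$. This proves \eqref{S1} and \eqref{S2}.

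\emph{Maximal functions.} The bound for $z^\pm$, which is a translate of its data, is Sobolev's inequality on each slab. For $\sigma_\delta^+$ let $y=x_3-v_\delta t$. If $|y|\gg\delta^2|t|$, then \eqref{dec2} bounds the kernel by $\lambda^3\delta\ip{\lambda\delta y}^{-2}$. Otherwise $|y|\lesssim\delta^2|t|\le\delta^2T$, and the kernel is bounded by $\lambda^3\delta\ip{\lambda\delta y}^{-1}$ if $\delta>\delta_0$ and by $\lambda^3\delta_0$ if $\delta=\delta_0$. Choose one point in each slab of width $1/\delta$, and apply $TT^*$ and Schur's test to evaluation at these points. We get
\[
\norm{\sigma_\delta^+}^2_{\M(v_\delta,1/\delta)}\lesssim(\lambda^2+\lambda^3)\log T\quad(\delta>\delta_0),\qquad\norm{\sigma_{\delta_0}^+}^2_{\M(v_{\delta_0},1/\delta_0)}\lesssim(\lambda^2+\lambda^3)\delta_0^3T .
\]
The same holds for $\sigma^-$, and \eqref{S3} follows.

\emph{Flux through slabs.} If $\omega-v\xi_3$ is strictly monotone in $\xi_3$, Plancherel's theorem in $(t,x_h)$ gives, for every $y$,
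\[
\iint|e^{-it\omega(D)}f|^2(x_h,y+vt)\,dx_h\,dt=C\int\frac{|\hat f|^2}{|\partial_{\xi_3}\omega-v|}\,d\xi .
\]
With Lemma \ref{lem:speed} this proves \eqref{S4} except for $G_\pm W$. For that term use Lemma \ref{lem:null}(d) and
\[
\frac d{dt}\int(2\pm h)\A_0^0W\cdot W=-\int w^2(\A_0^0\mp\A_0^3)W\cdot W,
\]
where $v=\pm1$ and $\ell=1$ in \eqref{weight}.
\end{proof}

\section{Energy estimates}\label{sec:energy}

\subsection{Bootstrap assumptions}
Let $W$ be a small $H^\infty$ solution on $[0,T']$ with $\dv b=0$, and let $n=k+3$. We introduce three auxiliary unknowns.

\emph{The normal form.} With $a^\pm$ from \eqref{alf}, let $F^\pm=\frac12\mathbf 1_{\{|D_h|\ge1/T\}}|a^\pm|^2$ and
\begin{equation}\label{nf}
d^\pm=\pm(-\nabla_h\Delta_h^{-1}\partial_3F^\pm,F^\pm),\qquad E^\pm=(0,d^\pm,\mp d^\pm),\qquad\widetilde W=W-E^+-E^- .
\end{equation}
Note that $\dv d^\pm=0$. If $a,a'\in H^m$ with $m\ge4$, the derivatives of $aa'$ of order at most $m$ lie in $L^2\cap L^2_{x_3}L^1_{x_h}$. Taking the horizontal Fourier transform, we obtain
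\begin{equation}\label{log}
(\log T)^{-1}\big\||D_h|^{-1}\mathbf 1_{\{|D_h|\ge1/T\}}(aa')\big\|_{H^m}+T\big\|\mathbf 1_{\{|D_h|<1/T\}}(aa')\big\|_{H^m}\lesssim\norm a_{H^m}\norm{a'}_{H^m}.
\end{equation}

\emph{The aligned vorticities.} These are $\Omega^\pm=B\cdot\curl u\mp\rho^{-1/2}B\cdot\curl B$.

\emph{The slow amplitudes.} Let $\chi$ be smooth and radial, with $\chi=0$ for $|\xi|\le2$ and $\chi=1$ for $|\xi|\ge3$. We use the quantization $\mathcal F[\Op(a)U](\xi)=\int e^{-iy\cdot\xi}a(W(y),\xi)U(y)\,dy$, and set
\[
V^\pm=\Op(l^\pm)\Delta^{N/2}W,\qquad l^\pm=\chi(\xi)(\A^0r^\pm)^\intercal .
\]
Then $l^\pm\xi_jA^j=\Lambda^\pm l^\pm$, and $\widehat{V^\pm}$ vanishes for $|\xi|\le2$.

Let $\mathcal E$ be the maximum, over both signs and all $\delta$, of the quantities
\begin{align}
&\norm W_{L^\infty H^N},\qquad\norm{\widetilde W}_{X^n},\tag{B1}\label{B1}\\
&\norm{\partial^\alpha G_\pm W}_{\K(\pm1,1)},&&|\alpha|\le N,\tag{B2}\label{B2}\\
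&\norm{\partial^\alpha\Omega^\pm}_{\K(v,1)},&&|\alpha|\le N-1,\quad v\in\{\mp1,v_\delta,-v_\delta\},\tag{B3}\label{B3}\\
&\norm{V^\pm}_{\K(v,1)},&&v\in\{1,-1,\mp v_\delta\},\tag{B4}\label{B4}\\
&\norm{(R_3V^\pm,\delta V^\pm)}_{\K(\pm v_\delta,1/\delta)}.\tag{B5}\label{B5}
\end{align}

\begin{proposition}\label{prop:boot}
Suppose that $T$ is sufficiently large, $\mathcal E\le\eps_1$ and $\vartheta:=\eps_1T^{7/12}\le1$. Then
\[
\mathcal E\lesssim\mathcal G:=\norm{W(0)}_{H^N}+\vartheta^{1/2}\eps_1 .
\]
\end{proposition}

We assume these hypotheses until the proposition is proved in Section \ref{sec:proof}. By \eqref{log}, $E^\pm=O_{H^{N-1}}(\eps_1^2\log T)$. By \eqref{KM}, any term $O_{L^2}(\eps_1^2\log T)$ is $O(\vartheta\eps_1)$ in all the $\K$ norms. We apply \eqref{split} to $\widetilde W$ and write
\begin{equation}\label{split2}
W=\mathsf g+z^++z^-+\sigma^++\sigma^-,\qquad\mathsf g=\mathsf f+\mathsf o+E^++E^- .
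\end{equation}
Proposition \ref{prop:lin} gives
\begin{equation}\label{low}
\norm{(\mathsf g,\partial_3\sigma^\pm,\partial_t\sigma^\pm)}_{L^1C^k}+T^{1/2}\norm{z^\pm}_{\M^k(\pm1,1)}+T^{1/2}\sum_\delta\norm{\sigma_\delta^\pm}_{\M^k(\pm v_\delta,1/\delta)}\lesssim\vartheta .
\end{equation}
For the time derivative we used that $\partial_t\sigma^\pm\pm\sqrt{g}(0,D)\,\partial_3\sigma^\pm$ has $L^1H^n$ norm $\lesssim\eps_1$, and that $\sqrt g(0,D)$ is bounded on $X^n$.

Call a quantity \emph{acceptable} if it is $O(\vartheta\eps_1^2)$. Quartic terms, of size $T\eps_1^4$, are acceptable. So are terms of size $T^{1/2}\eps_1^3$. By Lemma \ref{lem:tri} and \eqref{low}, a cubic term $\int_0^t\ip{\B(f,U),U'}\,dt'$ with $U,U'=O_{L^2}(\eps_1)$ is acceptable in each of the following cases:
\begin{enumerate}
\item[(R1)] $f$ is $\mathsf g$, $\partial_t\sigma^\pm$ or $\partial_3\sigma^\pm$;
\item[(R2)] $f=z^\pm$, and $U$ or $U'$ is $O(\eps_1)$ in $\K(\pm1,1)$;
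\item[(R3)] $f=\sigma^\pm$, and $U$ or $U'$ is $O(\eps_1)$ in $\K(\pm v_\delta,1/\delta)$ for every $\delta$.
\end{enumerate}
Multiplying $U'$ by a bounded weight does not affect these conditions. The quadratic expressions below carry at most $N+1$ derivatives, at most $N$ of which fall on one factor. The \emph{low factor} is one with at most $N/2$ derivatives. We absorb these derivatives in the symbol and decompose that factor by \eqref{split2}.

\subsection{Alfv\'en waves}

\begin{lemma}\label{lem:A}
$\norm{\Omega^\pm}_{L^\infty H^{N-1}}$ and the norms \eqref{B3} are $\lesssim\mathcal G$.
\end{lemma}

\begin{proof}
Let $D_\pm=\partial_t+(u\pm\rho^{-1/2}B)\cdot\nabla$. From \eqref{eqW},
\[
D_\pm u\mp\rho^{-1/2}D_\pm B=-\rho^{-1}\nabla q\pm\rho^{-1/2}B\dv u .
\]
Apply $B\cdot\curl$. The second derivatives on the right cancel. Thus $D_\pm\Omega^\pm$ is a sum of products, with coefficients smooth in $W$, of $\nabla W$ with one of
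\[
D_\pm W,\qquad\nabla\rho,\qquad\dv u,\qquad\nabla(u\pm\rho^{-1/2}B).
\]
By Lemma \ref{lem:null}(c) and $\dv b=0$, the linear part of each of these is a combination of components of $\nabla G_\pm W$. Let $|\alpha|\le N-1$, and let $h$ be $1$ or a weight \eqref{weight} with $\ell=1$. Then
\[
\frac d{dt}\int h|\partial^\alpha\Omega^\pm|^2=\int\partial_3h\,(\pm1-v+O(\eps_1))|\partial^\alpha\Omega^\pm|^2+\int\mathcal Q\,h\,\partial^\alpha\Omega^\pm+O(\eps_1^4),
\]
where $\mathcal Q$ is a sum of products $\partial^\beta W\,\partial^\gamma G_\pm W$.

The part $\mathsf g$ of the low factor is covered by (R1). The parts $z^\mp,\sigma^+,\sigma^-$ are covered by (R2) and (R3), using \eqref{B3} for $\partial^\alpha\Omega^\pm$. Since $G_\pm z^\pm=0$, the part $z^\pm$ occurs only when the other factor is $\partial^\gamma G_\pm W$, and then (R2) and \eqref{B2} apply. Taking $h=1$ gives the energy bound. The weights then give \eqref{B3}, since $|\pm1-v|\ge1-c_T$ for the speeds listed there.
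\end{proof}

\subsection{Slow waves}

\begin{lemma}\label{lem:S}
$\norm{V^\pm}_{L^\infty L^2}$ and the norms \eqref{B4}, \eqref{B5} are $\lesssim\mathcal G$.
\end{lemma}

\begin{proof}
We treat $V=V^+$; the other sign is symmetric. Write $l=l^+$, $\Lambda=\chi(2\xi)\Lambda^+$ and $H=\frac12(\Op(\Lambda)+\Op(\Lambda)^*)$.

\emph{Step 1: the equation.} With $\mathcal P(W)=iH\Op(l)-\Op(l)A^j(W)\partial_j$, we have
\begin{equation}\label{eqV}
\mathcal S:=(\partial_t+iH)V=\big(\Op(\partial_tl)+\mathcal P(W)\big)\Delta^{N/2}W-\Op(l)[\Delta^{N/2},A^j(W)]\partial_jW .
\end{equation}
Cut the symbols off to small $W$ and expand them in Fourier series in $W$. Each $\Op(a)$ becomes a rapidly convergent sum of operators $m(D)\gamma(W)$. We use the estimate of Coifman and Meyer \cite{CM}: $\norm{[m(D),\gamma]}_{L^2\to L^2}\lesssim\norm\gamma_{C^1}$ for $m\in S^1$. It implies that $[m(D),\gamma]$ maps $L^2$ to $H^1$ for $m\in S^0$. Since $l\,\xi_jA^j=\Lambda l$, only such commutators remain in $\mathcal P(W)$. So $W\mapsto\mathcal P(W)$ is a smooth map from a small ball of $C^1$ to the bounded operators on $L^2$, with $\mathcal P(0)=0$.

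By Taylor expansion, the first term of \eqref{eqV} is $\B_m(W,\Delta^{N/2}W)+O_{L^2}(\eps_1^3)$. Write $A(\xi)=\xi_jA^j$ and $\xi'=\xi+\eta$, and denote the argument of a linear Taylor term by square brackets. Up to a constant, $m(\eta,\xi)$ sends $(f,U)$ to
\begin{equation}\label{symb}
\begin{aligned}
\Big\{&-l_1[A_0(\eta)f](\xi')+\Lambda_0(\xi')l_1[f](\xi')+\tfrac12\big(\Lambda_1[f](\xi')+\Lambda_1[f](\xi)\big)l_0(\xi)\\
&-l_1[f](\xi')A_0(\xi)-l_0(\xi')A_1[f](\xi)\Big\}U .
\end{aligned}
\end{equation}
This vanishes at $\eta=0$ by the eigenvector identity. Taylor's formula and Peetre's inequality give
\begin{equation}\label{symb2}
|\partial_\xi^\alpha\partial_\eta^\beta m|\lesssim\ip\eta^3\ip\xi^{-\min(1,|\alpha|)} .
\end{equation}
Modulo $O_{L^2}(\eps_1^3)$, the second term of \eqref{eqV} is a combination of
\begin{equation}\label{leib}
l_0(D)\big[A_1^j(\partial^\alpha W)\partial_j\partial^\beta W\big],\qquad|\alpha|+|\beta|=N,\quad|\alpha|\ge1 .
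\end{equation}
Altogether, $\mathcal S$ is a finite sum of terms $\B(W,\partial^\gamma W)$ with $1\le|\gamma|\le N$, plus $O_{L^2}(\eps_1^3)$.

\emph{Step 2: reduction of the source.} Let $C_*$ be a large constant, fixed in Step 4. Let $h$ be $1$, or a weight \eqref{weight} with $(v,\ell)=(v_\delta,C_*/\delta)$, or one with $\ell=C_*$ and $v$ as in \eqref{B4}. We claim that $\int_0^t\ip{\mathcal S,hV}$ is acceptable.

The parts $\mathsf g,z^+,z^-,\sigma^-$ of the low factor are covered by (R1)--(R3) and \eqref{B4}. For $\sigma^+$ we split the other factor as $\partial^\gamma\Pi W+\partial^\gamma(1-\Pi)W$. We show that, up to acceptable contributions, what remains is a sum of terms
\begin{equation}\label{model}
\B(\sigma^+,\partial_\nu U_\nu),\qquad\nu\in\{0,3\},\qquad U_\nu=O_{H^1}(\eps_1).
\end{equation}

Suppose first that both inputs take values in $Z^\parallel$. By Lemma \ref{lem:null}(b), only $j=3$ contributes to \eqref{leib}, and this gives a term of type (R1) or \eqref{model}. By the same lemma and \eqref{slow}, every summand of \eqref{symb} vanishes when $\eta_3=\xi_3=0$. Therefore
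\[
m=\eta_3m_1+\xi_3\ip\xi^{-1}m_2,\qquad m_1=\frac{m-m|_{\eta_3=0}}{\eta_3},\qquad m_2=\frac{\ip\xi}{\xi_3}m|_{\eta_3=0}.
\]
Both symbols are admissible by \eqref{symb2}; for $m_2$, use Taylor's formula in $\xi_3$ where $|\xi_3|\le\ip{\xi_h}$. We again obtain terms of type (R1) and \eqref{model}.

Now consider $\partial^\gamma(q,u_h,b_h)$. If $\gamma_3\ge1$, we have \eqref{model} already. Otherwise we use the following identities, which hold modulo $O_{H^{N-1}}(\eps_1^2)$:
\[
\nabla_hq=\partial_3b_h-\partial_tu_h,\quad\dv_hu_h=-\partial_tb_3,\quad\dv_hb_h=-\partial_3b_3,\quad\curl_h(u\mp b)=\Omega^\pm .
\]
Horizontal Riesz transforms recover $\nabla_hu_h$ and $\nabla_hb_h$ from their divergence and curl. Hence
\[
\partial^\gamma(1-\Pi)W=\partial_tU_0+\partial_3U_3+U'+O_{L^2}(\eps_1^2),
\]
where $U'$ consists of horizontal Riesz transforms of $\partial^\alpha\Omega^\pm$ with $|\alpha|\le N-1$. The term $U'$ is covered by (R3) and \eqref{B3}.

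\emph{Step 3: the terms \eqref{model}.} Fix $\nu$ and let $Y=\B(\sigma^+,U_\nu)=O_{H^1}(\eps_1^2)$. By (R1) we may replace \eqref{model} by $\partial_\nu Y$. Integrate by parts. The boundary terms are $O(\eps_1^3)$. By \eqref{S2}, \eqref{B4}, \eqref{B5} and $|\partial_\nu h|\le\ell^{-1/2}w$,
\[
\int|\ip{Y,(\partial_\nu h)V}|\,dt\le\norm Y_{L^2L^2}\norm{(\partial_\nu h)V}_{L^2L^2}\lesssim\delta_0^{-1}T^{1/14}\eps_1^2\cdot\delta_0^{-1/2}\eps_1\lesssim T^{1/2}\eps_1^3 .
\]
It remains to bound $\int\ip{Y,h\partial_\nu V}$. Since $\Lambda_0\in\xi_3S^0$, for both values of $\nu$ we have $\partial_\nu V=m(D)\partial_3V+O_{H^{-1}}(\eps_1^2)$ with $m\in S^0$. The error gives a quartic term. Write
\[
m(D)\partial_3V=(1-\Delta)\ip D^{-1}m(D)R_3V=V_0+\partial_jV_j,
\]
where $V_0,\dots,V_3$ are $S^0$ multipliers applied to $R_3V$. Move $\partial_j$ onto $hY$. Every resulting term is covered by (R3), using \eqref{B5} and Lemma \ref{lem:tri} for $V_0,\dots,V_3$. This proves the claim.

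\emph{Step 4: positivity.} Taking $h=1$ gives $\norm V_{L^\infty L^2}\lesssim\mathcal G$. For the other weights, apply Lemma \ref{lem:comm} to each term in the expansion of $H$:
\[
\frac d{dt}\ip{hV,V}=\big\langle\big((\partial_{\xi_3}\Lambda_0)(D)-v\big)wV,wV\big\rangle+O\big((\ell^{-2}+\eps_1)\norm{wV}_{L^2}^2\big)+2\operatorname{Re}\ip{\mathcal S,hV}.
\]
We have $\Lambda_0=\omega_s$ for $|\xi|\ge3/2$. Since $\hat V=0$ for $|\xi|\le2$, Lemma \ref{lem:comm} shows that the part of $wV$ with $|\xi|\le3/2$ has norm $\lesssim\ell^{-1}\norm{wV}_{L^2}$. The same bound holds for $[R_3,w]V$. For $v=v_\delta$, Lemma \ref{lem:speed} therefore bounds the first two terms on the right from below by
\[
\tfrac12c_0\norm{wR_3V}_{L^2}^2+\big(c_T\delta^2-C\ell^{-2}-C\eps_1\big)\norm{wV}_{L^2}^2 .
\]
Here $\ell=C_*/\delta$ and $\eps_1\le T^{-7/12}\ll T^{-4/7}\le\delta^2$. So the bracket is $\gtrsim\delta^2$ when $C_*$ and $T$ are large. Integrating in time and taking the supremum over $a$ gives \eqref{B5}. For the speeds in \eqref{B4}, $\partial_{\xi_3}\omega_s-v$ has a fixed sign and is bounded away from zero, and the same argument applies.
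\end{proof}

\subsection{Time derivatives}

\begin{lemma}\label{lem:T}
$\norm{L^NW}_{L^\infty L^2}+\norm{G_\pm L^NW}_{\K(\pm1,1)}\lesssim\mathcal G$.
\end{lemma}

\begin{proof}
For $i\le N$ we have $\partial_t^iW=(-L)^iW+O_{H^{N-i}}(\eps_1^2)$. By Lemma \ref{lem:null}(c), the bounds \eqref{B2} thus extend to space-time derivatives of order at most $N$. Put $\zeta=\partial_t^{N-1}u_h$, $\phi=\partial_t^{N-1}q$ and
\[
U=\partial_t^NW+\zeta\cdot\nabla_h\Pi W-\tfrac12u_3\,\partial_3\partial_t^{N-1}W=L^NW+O_{L^2}(\eps_1^2).
\]
Since $C^1\Pi=C^2\Pi=0$, we find, modulo $O_{L^2}(\eps_1^3)$,
\begin{equation}\label{eqU}
\begin{aligned}
\A^\nu\partial_\nu U={}&-\sum_{i=1}^N\binom Ni\A_1^\nu(\partial_t^iW)\partial_\nu\partial_t^{N-i}W-\tfrac12(\partial_\nu u_3)\A_0^\nu\partial_3\partial_t^{N-1}W\\
&+\sum_{\nu=0,3}\A_0^\nu\big(\partial_\nu\zeta\cdot\nabla_h\Pi W+\zeta\cdot\nabla_h\partial_\nu\Pi W\big).
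\end{aligned}
\end{equation}
With $v=\pm1$ and $\ell=1$ in \eqref{weight},
\begin{equation}\label{enU}
\frac d{dt}\int(2\pm h)\A^0U\cdot U+\int w^2(\A^0\mp\A^3)U\cdot U=\int(2\pm h)\big((\partial_\nu\A^\nu)U+2\A^\nu\partial_\nu U\big)\cdot U .
\end{equation}

\emph{The flux.} By Lemma \ref{lem:null}(a) and (d), for some $c_1>0$,
\[
(\A^0\mp\A^3)U\cdot U\ge c_1|G_\pm U|^2-C\big(|G_\pm W|+|W|^2\big)|U|^2 .
\]
The last term is acceptable, since $\norm{w^2G_\pm W}_{L^1L^\infty}\lesssim T^{1/2}\eps_1$ by Sobolev's inequality and \eqref{B2}.

\emph{Terms with the low factor $\nabla_h\Pi W$.} By Lemma \ref{lem:null}(b) there are none in $\partial_\nu\A^\nu$. We have $\partial_t^Nb_h=\partial_3\zeta+O_{L^2}(\eps_1^2)$. So the terms $i=N$, $\nu=1,2$ of the first sum in \eqref{eqU} contribute
\[
-\A_0^0(\partial_t\zeta\cdot\nabla_h)\Pi W-J(\partial_3\zeta\cdot\nabla_h)\Pi W .
\]
As $\A_0^3=J+C^3$, adding the second line of \eqref{eqU} leaves only $(\partial_3\zeta\cdot\nabla_hu_3,0,0)$. Now add the terms $\nu=1,2$ containing $\partial_\nu u_3$, and multiply by $U$. Up to quartic terms the total is
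\[
\nabla_hu_3\cdot\Big(\partial_3\zeta\,\partial_t\phi-\tfrac12\partial_3\zeta\,\partial_t\phi-\tfrac12\partial_t\zeta\,\partial_3\phi\Big)=\tfrac12\nabla_hu_3\cdot\big(\partial_t(\phi\,\partial_3\zeta)-\partial_3(\phi\,\partial_t\zeta)\big).
\]
Integrate by parts against $2\pm h$. The boundary terms are $O(\eps_1^3)$. If the derivative falls on $u_3$, then (R1) applies, because $\Pi z^\pm=0$. If it falls on $h$, we get at most $T^{1/2}\eps_1^2\norm{w\phi}_{L^2L^2}\lesssim T^{1/2}\eps_1^3$ by \eqref{B2}.

\emph{The other cubic terms.} In these the low factor either carries a derivative $\partial_t$ or $\partial_3$, or is $\nabla_h(1-\Pi)W$. Replace $\partial_t$ by $-L$ in it and insert \eqref{split2}. Since $L\sigma^\pm=A_0^3\partial_3\sigma^\pm$ and $(1-\Pi)\sigma^\pm=0$, the contributions of $\mathsf g$ and $\sigma^\pm$ fall under (R1).

Since $Lz^+=\partial_3z^+$, the contribution of $z^+$ takes values in $Z^+$. As $\Pi z^+=0$, it appears only in trilinear expressions $\A_1^\nu(V)V'\cdot V''$. By Lemma \ref{lem:null}(a), such an expression is a sum of products in which one of the other two factors is a space-time derivative of $G_+W$. Hence (R2) applies. The same holds for $z^-$. Integrating \eqref{enU} in time finishes the proof.
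\end{proof}

\section{Closing the bootstrap -- proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{lemma}\label{lem:X}
$\norm{\widetilde W}_{X^n}\lesssim\mathcal G$.
\end{lemma}

\begin{proof}
From \eqref{eqW}, \eqref{L} and \eqref{nf},
\[
\NN(W_A^\pm,W_A^\pm)=(\mp\tfrac12\partial_3|a^\pm|^2,0,0),\qquad(L\mp\partial_3)E^\pm=(\mp\partial_3F^\pm,0,0).
\]
Also $(\partial_t\pm\partial_3)a^\pm=O_{H^{N-1}}(\eps_1^2)$. By \eqref{log}, therefore,
\[
(\partial_t+L)\widetilde W=\NN'(W)+O_{H^n}\big(\eps_1^3\log T+\eps_1^2T^{-1}\big),\qquad\NN'(W):=\NN(W,W)-\sum_\pm\NN(W_A^\pm,W_A^\pm).
\]
It suffices to show that $\norm{\NN'(W)}_{L^1H^n}\lesssim T^{7/12}\eps_1^2$.

Let $\lambda_0=T^{1/336}$ and $\underline W=\mathbf 1_{\{|D|\le\lambda_0\}}\widetilde W$. Since $N-n-1\ge140$,
\[
\norm{W-\underline W}_{H^{n+1}}\lesssim\lambda_0^{-140}\eps_1+\eps_1^2\log T\lesssim T^{-5/12}\eps_1 .
\]
So we may replace $W$ by $\underline W$, which satisfies
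\[
\norm{\underline W}_{L^\infty H^{n+1}}\lesssim\eps_1,\qquad\norm{\underline W}_{X^{n+i}}\lesssim\lambda_0^i\eps_1\quad(i\ge0).
\]
Decompose $\underline W$ by \eqref{split}. The interactions $(z^+,z^+)$ and $(z^-,z^-)$ are absent from $\NN'$. By the tame product estimate and \eqref{S1},
\[
\norm{\NN(\mathsf o,\mathsf o)}_{L^1H^n}\lesssim\norm{\mathsf o}_{L^1C^1}\norm{\mathsf o}_{L^\infty H^{n+1}}\lesssim T^{7/12}\eps_1^2 .
\]
We expand the remaining interactions by Leibniz's rule. They are of three kinds.
\begin{itemize}
\item One factor is $\mathsf f$. We put it in $L^1L^\infty$ using \eqref{S2}.
\item Both factors are among $\sigma^+,\sigma^-$. By Lemma \ref{lem:null}(b) one of them carries $\partial_3$, and we use \eqref{S2} for it.
\item The pair is $z^\pm$ with one of $z^\mp,\mathsf o,\sigma^+,\sigma^-$, or it is $\sigma^\pm$ with $\mathsf o$. We use \eqref{KM}, \eqref{S3} and \eqref{S4}.
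\end{itemize}
Each product has at most $n+1$ derivatives, so at most four powers of $\lambda_0$ are lost. The total is $\lesssim\lambda_0^4T^{1/2+1/14}\eps_1^2=T^{7/12}\eps_1^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boot}]
By Lemmas \ref{lem:A}, \ref{lem:S} and \ref{lem:X}, only $\norm W_{L^\infty H^N}$ and \eqref{B2} remain. For $(1-\chi(D))W$ both bounds follow from Lemma \ref{lem:X}, \eqref{S4} and the bound on $E^\pm$. For the high frequencies we use that, $N$ being even,
\[
\omega_f^N\hat W=A_0(\xi)^N\hat W+(\omega_f^N-\xi_3^N)(\hat W_A^++\hat W_A^-)+(\omega_f^N-\omega_s^N)(\hat W_S^++\hat W_S^-).
\]
By \eqref{char} and $\omega_f>c|\xi|$, the function $(\omega_f^N-\xi_3^N)/|\xi_h|^2$ is smooth for $\xi\ne0$. This cancels the singularity in \eqref{alf}. Hence, for $|\alpha|\le N$,
\[
\chi(D)\partial^\alpha W=m_0(D)L^NW+\sum_\pm\sum_{|\beta|\le N-1}m_\beta^\pm(D)\partial^\beta\Omega^\pm+\sum_\pm m^\pm(D)V^\pm+O_{L^2}(\eps_1^2).
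\]
All the symbols are in $S^0$, $m_0$ is scalar, and $m_\beta^\pm$ takes values in $Z^\pm$. Lemmas \ref{lem:A}--\ref{lem:T} now bound the $L^2$ norm. Applying $G_\pm$ removes $\Omega^\pm$. The same lemmas and Lemma \ref{lem:tri} bound all the other terms in $\K(\pm1,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By the local theory of symmetric hyperbolic systems \cite{Maj}, a solution continues, with its initial regularity, as long as $W$ stays small in $C^1$. By mollifying the data and passing to the limit, it suffices to treat $H^\infty$ solutions.

Let $\eps_1=K_1\eps$ and $T=(\vartheta/\eps_1)^{12/7}$, with $K_1$ large and $\vartheta$ small. For small $\eps$ the time $T$ is large. The quantity $\mathcal E$ is continuous in $T'$, and at $T'=0$ it is at most $C\eps+C\eps^2\log T\le\eps_1/2$. As long as $\mathcal E\le\eps_1$ and $T'\le T$, Proposition \ref{prop:boot} gives
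\[
\mathcal E\le C(K_1^{-1}+\vartheta^{1/2})\eps_1\le\eps_1/2 .
\]
So the solution reaches time $T$ with $\norm W_{H^N}\le\eps_1$. The norms of $W$ and of $(\rho-1,u,b)$ are comparable, and the theorem follows.
\end{proof}

\appendix

\section{Optimality of the time scale -- proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

In this appendix, scalar products in $\R^7$ and $L^2$ are those defined by $\A_0^0$.

\emph{Step 1: the degenerate direction.} Let $\xi_*$ be a unit vector pointing to the circle of Lemma \ref{lem:curv}, so that $0<\theta(\xi_*)<1$. Complete $e_1'=\xi_*$ to an orthonormal basis with $e_2'$ azimuthal and $e_3'$ meridional. Let $v_*=\nabla\omega_s(\xi_*)$. The Hessian of $\omega_s$ at $\xi_*$ annihilates $e_1'$ by homogeneity. It annihilates $e_3'$ by reflection symmetry and because $R''=0$. Since $\omega_s$ is odd and homogeneous,
\begin{equation}\label{flat}
|\omega_s(\xi)-v_*\cdot\xi|\le C_\mu(a_2^2+|a_3|^3)\qquad\text{for }\xi=a_je_j',\quad\mu\le|a_1|\le\mu^{-1},\quad|a_2|,|a_3|\le1 .
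\end{equation}
Let $r(\xi)$ be the normalization of $r^+(0,\xi)$, which is real and even, and let $r_*=r(\xi_*)$.

The conservative unknown $Y=(c^2(\rho-1)+b_3,\rho u,b)=W+O(|W|^2)$ solves
\[
(\partial_t+L)Y+\partial_jF^j(Y)=0,\qquad F^j(Y)=F_2^j(Y,Y)+O(|Y|^3),
\]
with $F_2^j$ symmetric and bilinear. Put $Q(Y,Y')=(\xi_{*j}F_2^j(Y,Y'),r_*)$ and $\Gamma=2Q(r_*,r_*)$. Consider plane waves in the direction $\xi_*$ with $b\cdot\xi_*=0$. First order perturbation of the simple eigenvalue $\Lambda^+$ shows that $\Gamma$ is its derivative along $r_*$.

We check that $\Gamma>0$. Denote the derivative along $r^+$ by a dot. By \eqref{slow} and \eqref{g} we have $\dot\rho=1$, $\dot\kappa=0$, $\dot B_\perp=-\frac g{1-g}B_\perp$ and $\dot\Lambda^+=\theta(g+\dot g)/(2\sqrt g)$. Differentiating \eqref{g} gives
\[
\Big(\theta^2+\frac{1-\theta^2}{(1-g)^2}\Big)(g+\dot g)=p''(1)+2p'(1)+\frac{3g^2(1-\theta^2)}{(1-g)^2}>0 .
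\]

\emph{Step 2: the wave packet.} Let $\phi(\tau,y)$ solve Burgers' equation $\partial_\tau\phi+\Gamma\phi\,\partial_1\phi=0$ with data $\alpha(y_1)\beta(y_2,y_3)$. Here $0\ne\alpha\in C_c^\infty$, and $\beta\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ on a disc. The solution is smooth until a time $\tau_*$, at which its $y_1$ derivative blows up above every point of that disc. By the one-dimensional Sobolev inequality, $\norm{\ip{D_1}^2\phi(\tau)}_{L^2}\to\infty$ as $\tau\to\tau_*$. Given $K'$, fix $\tau_0<\tau_*$ and $\lambda$ such that
\begin{equation}\label{large}
\norm{\mathbf 1_{\{|D_1|\le\lambda\}}\ip{D_1}^2\phi(\tau_0)}_{L^2}\ge K'+1 .
\end{equation}
Let $\psi=\mathbf 1_{\{|D_1|\ge\mu,\,|D|\le1/\mu\}}\phi$. As $\mu\to0$, $\psi\to\phi$ in $C^1([0,\tau_0];H^m)$ for every $m$. With $y_j=e_j'\cdot(x-v_*t)$ and large parameters $R$ and $T$, set
\[
\varphi(t,x)=\frac1T\,\psi\Big(\frac tT,\,y_1,\,\frac{y_2}{(RT)^{1/2}},\,\frac{y_3}{(RT)^{1/3}}\Big),\qquad\varphi'=\partial_{y_1}\varphi,\qquad\Phi=r(D)\varphi .
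\]
Then $\norm\Phi_{L^2}=\eta\norm\psi_{L^2}$, where $\eta=R^{5/12}T^{-7/12}$. Take $W(0)=\Phi(0)$, which satisfies $\dv b=0$. The corresponding $(\rho_0-1,u_0,b_0)$ has $H^N$ norm at most $C_1\eta$, with $C_1$ independent of $K',\mu,R,T$ once $\eta$ is small. We determine $T$ by $C_1\eta=\eps$, so that
\[
T=C_1^{12/7}R^{5/7}\eps^{-12/7}.
\]

Below, $o(1)$ denotes a quantity that can be made arbitrarily small by choosing first $\mu$ small, then $R$ large, and then $\eps$ small enough. On the Fourier support of $\varphi$ we have $r=r_*+O_\mu(T^{-1/3})$. Together with \eqref{flat}, this gives for $t\le\tau_0T$
\begin{equation}\label{res}
\begin{gathered}
\norm{\Phi-\varphi r_*}_{L^2}+T\norm{(\partial_t+L)\Phi+\Gamma\varphi\varphi'r_*}_{L^2}=o(1)\eta,\\
T\norm{\partial_j\Phi-\xi_{*j}\varphi'r_*}_{L^\infty}=o(1),\qquad T\norm{(\varphi,\varphi')}_{L^\infty}\le C_2,
\end{gathered}
\end{equation}
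with $C_2$ independent of $\mu,R,T$.

\emph{Step 3: comparison.} Suppose that the $H^N$ norm of the perturbation stays at most $K\eps$ for $t\le\tau_0T$, as long as the solution exists. Then it exists on all of $[0,\tau_0T]$. The conserved energy is $\int\frac12\rho|u|^2+\mathfrak e(\rho)+\frac12|b|^2$, where $\mathfrak e''=p'/\rho$ and $\mathfrak e(1)=\mathfrak e'(1)=0$. It equals $\frac12\norm Y_{L^2}^2+O(\eta^3)$. Burgers' equation conserves the $L^2$ norm. Hence both $\norm Y_{L^2}^2$ and $\norm\Phi_{L^2}^2$ are constant up to $o(1)\eta^2$. By \eqref{res},
\begin{align*}
\frac d{dt}\ip{Y,\Phi}&=\ip{F^j(Y),\partial_j\Phi}+\ip{Y,(\partial_t+L)\Phi}\\
&=\int\big(Q(Y,Y)-\Gamma\varphi\,(Y,r_*)\big)\varphi'\,dx+o(1)\frac{\eta^2}T .
\end{align*}
Define $\mathbf e\in\R^7$ by $(\cdot,\mathbf e)=2Q(r_*,\cdot)-\Gamma(\cdot,r_*)$, so that $\mathbf e\perp r_*$. Let $Z=Y-\varphi r_*$. Since $\int\varphi^2\varphi'=0$, the last integral equals
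\[
\int Q(Z,Z)\varphi'\,dx+\ip{Y,\varphi\varphi'\mathbf e}.
\]
The first term is at most $CC_2T^{-1}\norm Z_{L^2}^2$.

The second term is nonresonant. The eigenvalue $\omega_s(\xi_*)=v_*\cdot\xi_*$ of $A_0(\xi_*)$ is simple, so $\mathbf e=(A_0(\xi_*)-\omega_s(\xi_*))\mathbf e'$ for some $\mathbf e'$. The function $\Theta=\frac12\varphi^2\mathbf e'=O_{L^2}(\eta/T)$ satisfies
\[
\norm{(\partial_t+L)\Theta-\varphi\varphi'\mathbf e}_{L^2}=o(1)\eta/T .
\]
Integrating by parts and using $(\partial_t+L)Y=O_{L^2}(\eta^2)$, we get
\[
\int_0^t\ip{Y,\varphi\varphi'\mathbf e}\,dt'=O(\eta^2/T+\eta^3)+o(1)\eta^2=o(1)\eta^2 .
\]
Expanding the square and using $\norm{(Y-\Phi)(0)}_{L^2}\lesssim\eta^2$, we arrive at
\[
\norm{(Y-\Phi)(t)}_{L^2}^2\le o(1)\eta^2+\frac{CC_2}T\int_0^t\norm{Y-\Phi}_{L^2}^2\,dt' .
\]
Gronwall's lemma gives $\norm{W-\Phi}_{L^2}=o(1)\eta$ at $t=\tau_0T$. By \eqref{large},
\[
\norm{W(\tau_0T)}_{H^2}\gtrsim\big(K'+1-\ip\lambda^2o(1)\big)\eta\ge K'\eps/C_1,
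\]
with an implicit constant independent of $K'$. If $K'$ is a large enough multiple of $KC_1$, this contradicts the assumed bound. As $\tau_0$ and $R$ do not depend on $\eps$, Theorem \ref{thm:sharp} follows. \qed

\end{document}
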